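\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cb}{\mathrm{cb}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\mult}{\mathrm{m}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Approximately amenable $C^*$-algebras are nuclear}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Connes and Haagerup, a $C^*$-algebra is nuclear exactly when all of its derivations into dual bimodules are inner. We show that it suffices for these derivations to be pointwise limits of inner ones, with no bound on the implementing elements. Thus approximately amenable and pseudo-amenable $C^*$-algebras are nuclear, which settles a question going back to the work of Ghahramani and Loy. The analogous condition on normal derivations characterizes injective von Neumann algebras.
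\end{abstract}

\maketitle

\section{Introduction}

Among the many descriptions of nuclearity, one makes sense for every Banach algebra. Following Johnson, $A$ is \emph{amenable} if every bounded derivation $\delta$ from $A$ into a dual Banach $A$-bimodule is inner. For unital $A$ this is equivalent to the existence of a net $(\Delta_i)$ in the projective tensor product $A\hat\otimes A$ with
\begin{equation}\label{e:diag}
  \mult(\Delta_i)=1,\qquad \lim_i\|a\Delta_i-\Delta_i a\|_\wedge=0,\quad a\in A,
\end{equation}
where $\mult$ is the multiplication map, and
\begin{equation}\label{e:bdd}
  \sup_i\|\Delta_i\|_\wedge<\infty
\end{equation}
(\cite{J}). Connes proved that amenable $C^*$-algebras are nuclear \cite{C78}, and Haagerup proved the converse \cite{H83}.

Ghahramani and Loy \cite{GL} called $A$ \emph{approximately amenable} if for every $\delta$ as above there is a net $(x_i)$ in the module, not necessarily bounded, with
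\begin{equation}\label{e:appinner}
  \lim_i\|\delta(a)-(ax_i-x_ia)\|=0,\quad a\in A.
\end{equation}
For unital algebras this amounts to keeping \eqref{e:diag} and dropping \eqref{e:bdd} (see \cite{GZ}). They found Banach algebras which are approximately amenable without being amenable. Whether a $C^*$-algebra can be such an example has, to our knowledge, been open since then (see \cite{GL,CGZ,Z}). Choi, Ghahramani and Zhang ruled this out for reduced $C^*$-algebras of discrete groups \cite{CGZ}. Here we rule it out in general: every approximately amenable $C^*$-algebra is nuclear (Theorem~\ref{t:main}). In fact the commutators in \eqref{e:diag} need not tend to zero. It is enough that, on each finite set of unitaries, they can be made smaller than a universal constant.

With \eqref{e:bdd} in force, a weak$^*$ limit of the $\Delta_i$ yields a projection onto the commutant in every representation, and injectivity of $A^{**}$ follows (\cite{C78,BuP}; see also \cite{CS,P}). Without it there is no limit to take. In a tracial representation one can instead view $\Delta_i$ as a trace class operator and normalize its absolute value. But non-nuclearity need not be visible in any tracial representation. In general it is witnessed by unitaries in $A^{**}$, which can only be approximated strongly by unitaries in $A$. As $\Delta_i$ is chosen after the approximants, any error, however small, may be magnified by $\|\Delta_i\|_\wedge$. What is needed is an estimate in which this norm does not appear.

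The proof bears some resemblance to Brown, Carri\'on and White's work on decomposable approximations \cite{BCW}, which builds on \cite{HKW}. They work in $A^{**}$, treating the finite and properly infinite summands separately. When $A$ lacks the structure their argument needs, namely quasidiagonality, they tensor with the commutative algebra $C_0(0,1]$, where that structure is automatic. We also split the bidual, and we also gain structure from a commutative tensor factor. The structure we need is a representation of the free group which is covariant over the boundary of its Cayley tree. It appears after tensoring with $L^\infty(\Omega)$, where $\Omega$ is the space of random labellings of the edges of the tree (Lemma~\ref{l:boundary}). On the tree, a three-term recurrence gives the required estimate (Lemma~\ref{l:tree}). Gaining a free group from a Bernoulli extension has a precedent in the theorem of Gaboriau and Lyons \cite{GaL}, and our labellings define a tree-indexed random walk in the sense of Benjamini and Peres \cite{BP}. The recurrence is the radial one from harmonic analysis on free groups \cite{FP}.

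\section{Approximate expectations}

Inner products are linear in the first variable. We write $\overline d$ for the conjugate of $d\in\B(H)$, acting on $\overline H$. When $H\otimes\overline H$ is identified with the Hilbert--Schmidt operators on $H$, the operator $d\otimes\overline d$ becomes $T\mapsto dTd^*$.

\begin{definition}\label{d:exp}
Let $\rho\colon M\to\B(H)$ be a unital normal representation of a von Neumann algebra, let $\mathcal F\subset M$ be finite, and let $\eps>0$. An \emph{$(\mathcal F,\eps)$-expectation} for $\rho$ is a unital completely bounded $\rho(M)'$-bimodule map $\Phi\colon\B(H)\to\B(H)$ such that, for each $a\in\mathcal F$, the map
\begin{equation}
  T\longmapsto \rho(a)\Phi(T)-\Phi(T)\rho(a)
\end{equation}
has completely bounded norm at most $\eps$.
\end{definition}

We do not ask that $\Phi$ be positive or normal, and we impose no bound on $\|\Phi\|_{\cb}$. Everything in the paper rests on the next theorem. No attempt has been made to optimize the constant.

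\begin{theorem}\label{t:tech}
Let $M$ be a von Neumann algebra and let $A\subset M$ be a $\sigma$-weakly dense $C^*$-subalgebra containing $1_M$. Then $M$ is injective if and only if every unital normal representation of $M$ has an $(\mathcal F,\frac1{250})$-expectation for every finite set $\mathcal F$ of unitaries in $A$.
\end{theorem}

If $M$ is injective then so is $\rho(M)'$, and a conditional expectation onto $\rho(M)'$ works for all $\mathcal F$ at once. The converse comes from comparing two propositions. The first contains the new ideas and is proved in Section~\ref{s:tree}.

\begin{proposition}\label{p:upper}
Let $u_1,\dots,u_n$ and $d_1,\dots,d_n$ be unitaries on a Hilbert space $H$, with
\begin{equation}\label{e:gap}
  \Big\|\frac1n\sum_{j=1}^n d_j\otimes\overline{d_j}\Big\|\le\frac14.
\end{equation}
Suppose that $\Phi\colon\B(H)\to\B(H)$ is a unital completely bounded bimodule map over $C^*(d_1,\dots,d_n)$, and that $\|[u_j,\Phi(\cdot)]\|_{\cb}\le\frac1{250}$ for all $j$. Then every unit vector $\xi\in H$ satisfies
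\begin{equation}\label{e:upper}
  \frac1n\sum_{j=1}^n\Re\langle u_jd_j\xi,\xi\rangle<\frac78.
\end{equation}
\end{proposition}

The second is assembled from standard structure theory.

\begin{proposition}\label{p:lower}
Let $M$ be a von Neumann algebra which is not injective. Then there are a unital normal representation $\rho\colon M\to\B(H)$, unitaries $w_1,\dots,w_n\in M$, unitaries $d_1,\dots,d_n\in\rho(M)'$ satisfying \eqref{e:gap}, and a unit vector $\xi\in H$ such that
\begin{equation}\label{e:lower}
  \frac1n\sum_{j=1}^n\Re\langle\rho(w_j)d_j\xi,\xi\rangle>\frac78.
\end{equation}
\end{proposition}

Theorem~\ref{t:tech} follows at once. Suppose that $M$ is not injective, and take $\rho$, $w_j$, $d_j$ and $\xi$ from Proposition~\ref{p:lower}. By Kaplansky's density theorem, the unitary group of $A$ is $\sigma$-strongly dense in that of $M$. So \eqref{e:lower} persists when the $w_j$ are replaced by suitable unitaries $u_j\in A$. Proposition~\ref{p:upper} then shows that $\rho$ has no $(\{u_1,\dots,u_n\},\frac1{250})$-expectation.

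The rest of this section proves Proposition~\ref{p:lower}. We use the following criterion of Haagerup (\cite[Lemma~2.2]{H85}, extending work of Connes \cite{C76}). A finite von Neumann algebra is injective if and only if
\begin{equation}\label{e:haagerup}
  \Big\|\sum_{i=1}^k zv_i\otimes\overline{zv_i}\Big\|_{\min}=k
\end{equation}
for all of its unitaries $v_1,\dots,v_k$ and all of its non-zero central projections $z$.

\begin{lemma}\label{l:corner}
Let $N$ be a non-injective von Neumann algebra with a faithful normal semifinite trace $\Tr$. Then there are a projection $p\in N$ with $0<\Tr(p)<\infty$, unitaries $w_1,\dots,w_n\in N$, and unitaries $d_1,\dots,d_n$ on $L^2(N,\Tr)p$ which commute with the left action of $N$ and satisfy \eqref{e:gap}, such that the vector $p\in L^2(N,\Tr)p$ is fixed by each $w_jd_j$.
\end{lemma}

\begin{proof}
Represent $N$ on a Hilbert space $L$. The projections of finite trace form a directed set with supremum $1$. If for each such $p$ there were a conditional expectation $E_p\colon\B(pL)\to pNp$, then a point-$\sigma$-weak limit of the maps $T\mapsto E_p(pTp)$ would be a conditional expectation onto $N$. So some $pNp$ is not injective. Apply Haagerup's criterion to $pNp$ and replace $p$ by the resulting projection $z$. We obtain unitaries $v_1,\dots,v_k\in pNp$ with
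\begin{equation}
  \theta:=\Big\|\frac1k\sum_{i=1}^k v_i\otimes\overline{v_i}\Big\|_{\min}<1.
\end{equation}
Choose $l$ with $\theta^l\le\frac14$, put $n=k^l$, and list the products $v_{i_1}\cdots v_{i_l}$, with multiplicity, as $x_1,\dots,x_n$. Then $\|\frac1n\sum_jx_j\otimes\overline{x_j}\|_{\min}\le\frac14$.

Let $w_j=x_j+1-p$, and let $d_j$ be right multiplication by $x_j^*$. Sending $x\in pNp$ to right multiplication by $x^*$ is a unital conjugate-linear $^*$-homomorphism, so the $d_j$ are unitaries satisfying \eqref{e:gap}. Finally, $w_jd_jp=x_jx_j^*=p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lower}]
Either the finite or the properly infinite summand of $M$ fails to be injective. Representations of a summand give representations of $M$, and its unitaries extend to unitaries of $M$. We may therefore assume that $M$ is finite or properly infinite. In the finite case, apply Lemma~\ref{l:corner} with $N=M$, and take $H=L^2(M,\Tr)p$ and $\xi=\Tr(p)^{-1/2}p$.

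Now let $M$ be properly infinite, so that $M\cong M\overline\otimes\B(L^2(\R))$. By Takesaki duality, $M\cong N\rtimes_\alpha\R$, where the continuous core $N$ of $M$ is semifinite (\cite[Chapters X and XII]{T}). A crossed product of an injective algebra by $\R$ is injective (\cite[Section~6]{C76}), so $N$ is not injective. Take $p$, $w_j$ and $d_j$ from Lemma~\ref{l:corner}.

The crossed product acts on $L^2(\R)\otimes L^2(N,\Tr)$ by its regular representation. Here $\R$ acts by translation in the first variable, and $x\in N$ acts by $(x\zeta)(t)=\alpha_{-t}(x)\zeta(t)$. The subspace $H=L^2(\R)\otimes L^2(N,\Tr)p$ is invariant; let $\rho$ be the restriction to it. The unitaries $1\otimes d_j$ lie in $\rho(M)'$ and satisfy \eqref{e:gap}. For $r>0$, consider the unit vector $\xi_r=(r\Tr(p))^{-1/2}\,1_{[0,r]}\otimes p$. We have
\begin{equation}
  \langle\rho(w_j)(1\otimes d_j)\xi_r,\xi_r\rangle
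  =\frac1{r\Tr(p)}\int_0^r\langle\alpha_{-t}(w_j)d_jp,p\rangle\,dt.
\end{equation}
The integrand is continuous, with value $\Tr(p)$ at $t=0$. So the right hand side tends to $1$ as $r\to0$, and \eqref{e:lower} holds for small $r$.
\end{proof}

\section{Randomly labelled trees}\label{s:tree}

Let $\F$ be the free group on $s_1$ and $s_2$, and put $\mathcal S=\{s_1^{\pm1},s_2^{\pm1}\}$. For $g\ne e$, write $|g|$ for the length and $g_1$ for the first letter of the reduced word $g$. The group acts on the space $\partial\F$ of infinite reduced words, and on $C(\partial\F)$ by $(g\cdot f)(\beta)=f(g^{-1}\beta)$. Let $p_g\in C(\partial\F)$ be the indicator function of the set of words beginning with $g$. The projections $p_g$ with $|g|=k$ are pairwise orthogonal and sum to $1$. For $s\in\mathcal S$,
\begin{equation}\label{e:cyl}
  s\cdot p_g=p_{sg}\quad(g_1\ne s^{-1}),\qquad s\cdot(1-p_{s^{-1}})=p_s.
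\end{equation}

A unitary representation $\pi$ of $\F$ which is covariant for a unital representation of $C(\partial\F)$ is weakly contained in the regular representation (cf.\ \cite{Ku}). It therefore obeys Kesten's bound $\|\sum_{s\in\mathcal S}\pi(s)\|\le2\sqrt3$ (\cite{K}). Our first lemma shows that a slightly weaker bound survives when covariance is only approximate and the representation of $C(\partial\F)$ is replaced by a completely bounded map of arbitrary norm.

\begin{lemma}\label{l:tree}
Let $\pi$ be a unitary representation of $\F$ on $\mathcal K$, and let $\Psi\colon C(\partial\F)\to\B(\mathcal K)$ be unital and completely bounded. Suppose that the maps
\begin{equation}\label{e:defect}
  D_s(f)=\pi(s)\Psi(f)\pi(s)^*-\Psi(s\cdot f)
\end{equation}
satisfy $\|D_s\|_{\cb}\le\eps:=\frac1{250}$ for $s=s_1,s_2$. Then the spectrum of the self-adjoint operator $S=\sum_{s\in\mathcal S}\pi(s)$ is contained in $(-\infty,\frac72)$.
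\end{lemma}

\begin{proof}
Since $D_{s^{-1}}(f)=-\pi(s)^*D_s(s^{-1}\cdot f)\pi(s)$, the bound on $D_s$ holds for all $s\in\mathcal S$. The hypotheses are preserved on averaging $\Psi$ with $f\mapsto\Psi(f^*)^*$, so we may assume that $\Psi$ preserves adjoints.

Suppose that $\lambda\ge\frac72$ is in the spectrum of $S$. Choose a state on $\B(\mathcal K)$ vanishing on $(S-\lambda)^2$, and compose $\pi$ and $\Psi$ with its GNS representation. In this way we may assume that $S\xi=\lambda\xi$ for a unit vector $\xi$. Let $\mu>\nu$ be the roots of $x^2-\lambda x+3$. Then
\begin{equation}\label{e:roots}
  \mu+\nu=\lambda,\qquad \mu\nu=3,\qquad \mu\ge2,\qquad \mu-\nu=\sqrt{\lambda^2-12}\ge\tfrac12.
\end{equation}

A column of pairwise orthogonal projections $q_1,\dots,q_r\in C(\partial\F)$ has norm at most one. Hence, for a completely bounded map $\Theta$ from $C(\partial\F)$ to $\B(\mathcal K)$ and unit vectors $\eta,\zeta_1,\dots,\zeta_r$,
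\begin{equation}\label{e:column}
  \Big|\sum_{i=1}^r\langle\Theta(q_i)\eta,\zeta_i\rangle\Big|\le r^{1/2}\|\Theta\|_{\cb}.
\end{equation}
Put $y_0=1$ and
\begin{equation}
  y_k=\sum_{|g|=k}\langle\Psi(p_g)\xi,\pi(g)\xi\rangle,\quad k\ge1.
\end{equation}
There are $4\cdot3^{k-1}$ words of length $k$, so \eqref{e:column} gives
\begin{equation}\label{e:growth}
  |y_k|\le2\cdot3^{k/2}\|\Psi\|_{\cb}.
\end{equation}
We claim that
\begin{equation}\label{e:rec}
  |y_{k+1}-\lambda y_k+3y_{k-1}|\le8\eps\,3^{k/2},\quad k\ge1.
\end{equation}

Fix $s\in\mathcal S$ and a unit vector $\eta$. If $g_1\ne s^{-1}$, then \eqref{e:cyl} and \eqref{e:defect} give
\[
  \langle\Psi(p_{sg})\eta,\pi(sg)\xi\rangle
  =\langle\Psi(p_g)\pi(s)^*\eta,\pi(g)\xi\rangle-\langle D_s(p_g)\eta,\pi(sg)\xi\rangle.
\]
There are $3^k$ such words $g$ of length $k$. Write $x\approx_\gamma y$ for $|x-y|\le\gamma$. Applying \eqref{e:column} to $D_s$, we get
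\begin{equation}\label{e:move}
  \sum_{\substack{|g|=k\\ g_1\ne s^{-1}}}\langle\Psi(p_{sg})\eta,\pi(sg)\xi\rangle
  \approx_{\eps3^{k/2}}
  \sum_{\substack{|g|=k\\ g_1\ne s^{-1}}}\langle\Psi(p_g)\pi(s)^*\eta,\pi(g)\xi\rangle.
\end{equation}
Take $\eta=\xi$ and sum over $s$. For fixed $g$ we have $\sum_{s\ne g_1^{-1}}\pi(s)^*\xi=\lambda\xi-\pi(g_1)\xi$. Therefore
\begin{equation}\label{e:first}
  y_{k+1}\approx_{4\eps3^{k/2}}\lambda y_k-t_k,
  \quad\text{where }t_k=\sum_{|g|=k}\langle\Psi(p_g)\pi(g_1)\xi,\pi(g)\xi\rangle.
\end{equation}
For $k\ge2$, use \eqref{e:move} with $k-1$ in place of $k$ and with $\eta=\pi(s)\xi$, and sum over $s$. The left hand sides add up to $t_k$. On the right, each word of length $k-1$ occurs three times. So
\begin{equation}\label{e:second}
  t_k\approx_{4\eps3^{(k-1)/2}}3y_{k-1}.
\end{equation}
For $k=1$, the second identity in \eqref{e:cyl} and unitality of $\Psi$ give
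\begin{equation}\label{e:root}
  \big\|\Psi(p_s)\pi(s)-\pi(s)\big(1-\Psi(p_{s^{-1}})\big)\big\|\le\eps,\quad s\in\mathcal S.
\end{equation}
Hence $t_1\approx_{4\eps}\sum_s\big(1-\langle\Psi(p_{s^{-1}})\xi,\xi\rangle\big)=3$, and \eqref{e:second} holds in this case too. Now \eqref{e:first} and \eqref{e:second} prove \eqref{e:rec}.

Set $z_k=y_{k+1}-\nu y_k$. By \eqref{e:roots}, $z_k-\mu z_{k-1}=y_{k+1}-\lambda y_k+3y_{k-1}$. Since $\mu>\sqrt3$, the estimate \eqref{e:growth} shows that $\mu^{-k}z_k\to0$.\footnote{This is the only use of the norm of $\Psi$, and all that matters is that it is finite.} Thus $z_0=-\sum_{k\ge1}\mu^{-k}(z_k-\mu z_{k-1})$, and \eqref{e:rec} yields
\begin{equation}\label{e:y1}
  |y_1-\nu|=|z_0|\le8\eps\sum_{k\ge1}\Big(\frac{\sqrt3}2\Big)^k=8\eps(3+2\sqrt3)\le52\eps.
\end{equation}
On the other hand, each $\Psi(p_s)$ is self-adjoint, so \eqref{e:root} gives
\begin{equation}\label{e:sym}
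  \overline{y_1}=\sum_{s\in\mathcal S}\langle\Psi(p_s)\pi(s)\xi,\xi\rangle
  \approx_{4\eps}\lambda-\sum_{s\in\mathcal S}\langle\Psi(p_{s^{-1}})\xi,\pi(s^{-1})\xi\rangle
  =\lambda-y_1.
\end{equation}
Combining \eqref{e:y1} and \eqref{e:sym}, we find $\mu-\nu=\lambda-2\nu\le108\eps<\frac12$. This contradicts \eqref{e:roots}.
\end{proof}

Next we manufacture a boundary structure from unitaries $d_1,\dots,d_n\in\B(H)$ satisfying \eqref{e:gap}. The edges of the Cayley tree of $\F$ are indexed by $\F\times\{s_1,s_2\}$, with $(x,s)$ joining $x$ to $xs$. Let
\begin{equation}
  \Omega=\{1,\dots,n\}^{\F\times\{s_1,s_2\}},
\end{equation}
equipped with the uniform product measure. Let $\chi_{x,s,j}\in L^\infty(\Omega)$ be the indicator function of the event that $(x,s)$ has label $j$. Translation of labellings gives a unitary representation $U$ of $\F$ on $L^2(\Omega)$ which fixes the constants and satisfies $U_g\chi_{x,s,j}U_g^*=\chi_{gx,s,j}$. As $\F$ is free, the formula
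\begin{equation}\label{e:sigma}
  \sigma(s)=\sum_{j=1}^n\chi_{e,s,j}U_s\otimes d_j,\quad s=s_1,s_2,
\end{equation}
defines a unitary representation $\sigma$ of $\F$ on $\mathcal K=L^2(\Omega)\otimes H$.

\begin{lemma}\label{l:boundary}
There is a unital completely positive map $E\colon C(\partial\F)\to\B(\mathcal K)$ whose range commutes with $L^\infty(\Omega)\otimes1$, and such that
\begin{equation}\label{e:equiv}
  \sigma(g)E(f)\sigma(g)^*=E(g\cdot f),\quad g\in\F,\ f\in C(\partial\F).
\end{equation}
\end{lemma}

\begin{proof}
The space $H$ is an orthogonal sum of separable subspaces reducing all the $d_j$, and \eqref{e:gap} passes to each of them. Taking a direct sum of the resulting maps, we may assume that $H$ is separable. Fix an injective positive Hilbert--Schmidt operator $b$ on $H$.

By \eqref{e:sigma}, $\sigma(g)=c_g(U_g\otimes1)$ for a function $c_g\colon\Omega\to\B(H)$. The value $c_g(\omega)$ is an ordered product with one factor for each edge of the geodesic from $e$ to $g$. If the edge has label $j$, this factor is $d_j$ or $d_j^*$, according to the direction in which the edge is traversed. The labels of distinct edges are independent. So the map $T\mapsto\int_\Omega c_g(\omega)Tc_g(\omega)^*\,d\omega$ is a composition of $|g|$ maps, each of which is
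\[
  T\mapsto\frac1n\sum_jd_jTd_j^*\qquad\text{or}\qquad T\mapsto\frac1n\sum_jd_j^*Td_j.
\]
These two maps are adjoint to one another on the Hilbert--Schmidt operators, where they have norm at most $\frac14$ by \eqref{e:gap}. Consequently, for $\varphi\in L^\infty(\Omega)$ and $\eta\in H$,
\begin{align}
  \|(1\otimes b)\sigma(g)^*(\varphi\otimes\eta)\|^2
  &=\int_\Omega|\varphi(\omega)|^2\langle c_g(\omega)b^2c_g(\omega)^*\eta,\eta\rangle\,d\omega\nonumber\\
  &\le4^{-|g|}\,\|b^2\|_2\,\|\varphi\|_\infty^2\|\eta\|^2.\label{e:decay}
\end{align}
This is summable over $g\in\F$, because there are $4\cdot3^{k-1}$ words of length $k$.

Define an operator $W$ from $\mathcal K$ to $\ell^2(\F)\otimes\mathcal K$ by
\begin{equation}
  W\zeta=\sum_{x\in\F}\delta_x\otimes(1\otimes b)\sigma(x)^*\zeta,
\end{equation}
on the domain of all $\zeta$ for which the sum converges. It is closed, since its coordinates are bounded operators and its domain is maximal. It is densely defined by \eqref{e:decay}, and injective because $b$ is. Hence the polar decomposition $W=V|W|$ has $V$ an isometry. If $Y$ and $Z$ are unitaries with $WY=ZW$, then $VY=ZV$ by uniqueness of the polar decomposition.

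We use this twice. First, $W\sigma(g)=(L_g\otimes1)W$, where $L$ is the left regular representation. Second, for a unitary $\varphi\in L^\infty(\Omega)$ we have $\sigma(x)^*(\varphi\otimes1)=(U_x^*\varphi U_x\otimes1)\sigma(x)^*$. So $W(\varphi\otimes1)=Z_\varphi W$, where $Z_\varphi=\bigoplus_{x\in\F}(U_x^*\varphi U_x\otimes1)$ commutes with $\ell^\infty(\F)\otimes1$. Thus
\begin{equation}\label{e:V}
  V\sigma(g)=(L_g\otimes1)V,\qquad V(\varphi\otimes1)=Z_\varphi V.
\end{equation}
Fix $\beta\in\partial\F$. For $f\in C(\partial\F)$, define $\tilde f\in\ell^\infty(\F)$ by $\tilde f(x)=f(x\beta)$. Then $f\mapsto\tilde f$ is a unital $^*$-homomorphism with $L_g\tilde fL_g^*=\widetilde{g\cdot f}$. By \eqref{e:V}, the map $E(f)=V^*(\tilde f\otimes1)V$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:upper}]
Fix an orthonormal basis of $L^2(\Omega)$, and regard operators on $\mathcal K$ as matrices over $\B(H)$. Applying a completely bounded map $\Theta\colon\B(H)\to\B(H)$ to each entry gives a map $\widehat\Theta\colon\B(\mathcal K)\to\B(\mathcal K)$ with the same completely bounded norm. It is a bimodule map over $\B(L^2(\Omega))\otimes1$.\footnote{Normality is not needed here. For $y\in\B(L^2(\Omega))$, each entry of $(y\otimes1)T$ or $T(y\otimes1)$ is a norm convergent series in the entries of $T$.} The map $\widehat\Phi$ is also unital and a bimodule map over $1\otimes C^*(d_1,\dots,d_n)$. By \eqref{e:sigma}, it therefore commutes with conjugation by each $\sigma(g)$.

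Let $\Psi=\widehat\Phi\circ E$, with $E$ as in Lemma~\ref{l:boundary}. Then $\Psi$ is unital and completely bounded, its range commutes with $L^\infty(\Omega)\otimes1$, and
\begin{equation}\label{e:Psi}
  \sigma(g)\Psi(f)\sigma(g)^*=\Psi(g\cdot f),\quad g\in\F,\ f\in C(\partial\F).
\end{equation}
Define a second unitary representation $\pi$ of $\F$ on $\mathcal K$ by
\begin{equation}
  \pi(s)=v_s\sigma(s),\quad\text{where }v_s=\sum_{j=1}^n\chi_{e,s,j}\otimes u_j,\quad s=s_1,s_2.
\end{equation}
Write $\Theta_j=[u_j,\Phi(\cdot)]$. For $s=s_1,s_2$, equation \eqref{e:Psi} gives
\begin{align}
  \pi(s)\Psi(f)\pi(s)^*-\Psi(s\cdot f)
  &=[v_s,\Psi(s\cdot f)]\,v_s^*\nonumber\\
  &=\Big(\sum_{j=1}^n(\chi_{e,s,j}\otimes1)\,\widehat{\Theta_j}\big(E(s\cdot f)\big)\Big)v_s^*.
\end{align}
The projections $\chi_{e,s,j}\otimes1$ are pairwise orthogonal and commute with the range of each $\widehat{\Theta_j}\circ E$. The last sum is thus block diagonal, and as a function of $f$ it has completely bounded norm at most $\max_j\|\Theta_j\|_{\cb}\le\frac1{250}$.

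Lemma~\ref{l:tree} now applies. Evaluating at the unit vector $1\otimes\xi$, and using $U_s1=1$, we obtain
\begin{equation}
  \frac4n\sum_{j=1}^n\Re\langle u_jd_j\xi,\xi\rangle
  =\sum_{s\in\mathcal S}\langle\pi(s)(1\otimes\xi),1\otimes\xi\rangle<\frac72,
\end{equation}
which is \eqref{e:upper}.
\end{proof}

\section{The main theorem}

For a $C^*$-algebra $A$, write $\tilde A=A+\mathbb C1\subset A^{**}$. The Haagerup norm of an element $\Delta$ of the algebraic tensor product $\tilde A\odot\tilde A$ is
\[
  \|\Delta\|_h=\inf\Big\{\Big\|\sum_ka_ka_k^*\Big\|^{1/2}\Big\|\sum_kb_k^*b_k\Big\|^{1/2}:\Delta=\sum_ka_k\otimes b_k\Big\}.
\]
It is dominated by the projective norm. Recall from \cite{GZ} that $A$ is \emph{pseudo-amenable} if there is a net $(\Delta_i)$ in $A\hat\otimes A$, not necessarily bounded, with $a\Delta_i-\Delta_ia\to0$ and $\mult(\Delta_i)a\to a$ for all $a\in A$.

\begin{theorem}\label{t:main}
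For a $C^*$-algebra $A$, the following are equivalent:
\begin{enumerate}
\item\label{i:nuc} $A$ is nuclear;
\item\label{i:am} $A$ is amenable;
\item\label{i:app} $A$ is approximately amenable;
\item\label{i:ps} $A$ is pseudo-amenable;
\item\label{i:h} for every finite set $\mathcal F$ of unitaries in $\tilde A$, there is $\Delta\in\tilde A\odot\tilde A$ with $\mult(\Delta)=1$ and $\|u\Delta-\Delta u\|_h\le\frac1{250}$ for all $u\in\mathcal F$.
\end{enumerate}
\end{theorem}

To apply Theorem~\ref{t:tech} we need a bimodule in which approximate innerness produces approximate expectations. Let $\rho\colon M\to\B(H)$ be a unital normal representation of a von Neumann algebra. The completely bounded maps on $\B(H)$ form a dual Banach space, whose weak$^*$ topology agrees on bounded sets with the point-$\sigma$-weak topology. Let $\mathcal X_\rho$ be the weak$^*$ closed subspace of $\rho(M)'$-bimodule maps which vanish at $1$. Make it an $M$-bimodule by
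\begin{equation}
  (a\cdot\Theta\cdot b)(T)=\rho(a)\Theta(T)\rho(b).
\end{equation}
The left and right actions are separately weak$^*$ continuous in both variables. In other words, $\mathcal X_\rho$ is a normal dual Banach $M$-bimodule. The formula
\begin{equation}
  \delta_\rho(a)(T)=\rho(a)T-T\rho(a)
\end{equation}
defines a weak$^*$ continuous derivation $\delta_\rho\colon M\to\mathcal X_\rho$. If $\Theta\in\mathcal X_\rho$, then $\Phi=\id-\Theta$ is a unital completely bounded $\rho(M)'$-bimodule map, and
\begin{equation}\label{e:inner}
  \|[\rho(a),\Phi(\cdot)]\|_{\cb}=\|\delta_\rho(a)-(a\cdot\Theta-\Theta\cdot a)\|_{\cb},\quad a\in M.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The implication (\ref{i:nuc})$\Rightarrow$(\ref{i:am}) is Haagerup's theorem \cite{H83}, and (\ref{i:am})$\Rightarrow$(\ref{i:app}) is trivial. Conditions (\ref{i:app}) and (\ref{i:ps}) are equivalent for every Banach algebra with a bounded approximate identity (\cite[Proposition~3.2]{GZ}). If $A$ is nuclear, then $\tilde A$ is nuclear and so has a net as in \eqref{e:diag}. Approximate a suitable term of this net by some $\Delta'\in\tilde A\odot\tilde A$, and put $\Delta=\Delta'+(1-\mult(\Delta'))\otimes1$. This gives (\ref{i:h}).

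It remains to show that each of (\ref{i:app}) and (\ref{i:h}) implies (\ref{i:nuc}). A $C^*$-algebra with injective bidual is nuclear (\cite{C76,CE}). So, by Theorem~\ref{t:tech} applied to $\tilde A\subset A^{**}$, it suffices to find an $(\mathcal F,\frac1{250})$-expectation for a given unital normal representation $\rho\colon A^{**}\to\B(H)$ and a given finite set $\mathcal F$ of unitaries in $\tilde A$.

Under (\ref{i:app}), the restriction of $\delta_\rho$ to $A$ satisfies \eqref{e:appinner}. Both sides of \eqref{e:inner} are unchanged when a scalar is added to $a$. So there is $\Theta\in\mathcal X_\rho$ for which $\id-\Theta$ is an $(\mathcal F,\frac1{250})$-expectation.

Under (\ref{i:h}), write $\Delta=\sum_ka_k\otimes b_k$ and put $\Phi(T)=\sum_k\rho(a_k)T\rho(b_k)$. This is a unital completely bounded $\rho(A^{**})'$-bimodule map. The map $[\rho(u),\Phi(\cdot)]$ is obtained from $u\Delta-\Delta u$ in the same way, so its completely bounded norm is at most $\|u\Delta-\Delta u\|_h$.
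\end{proof}

The same bimodule gives the von Neumann algebra version.

\begin{corollary}\label{c:vn}
A von Neumann algebra $M$ is injective if and only if every weak$^*$ continuous derivation from $M$ into a normal dual Banach $M$-bimodule is approximately inner in the sense of \eqref{e:appinner}.
\end{corollary}

\begin{proof}
When $M$ is injective, all such derivations are inner, by work of Johnson, Kadison and Ringrose, Connes, and Elliott (see \cite[Chapter~6]{R}). For the converse, apply the hypothesis to each $\delta_\rho$, and use \eqref{e:inner} and Theorem~\ref{t:tech} with $A=M$.
\end{proof}

Finally, a separation argument shows that the failure of nuclearity is always witnessed by a single finite identity.

\begin{corollary}\label{c:cert}
A unital $C^*$-algebra $A$ fails to be nuclear if and only if there are unitaries $u_1,\dots,u_n\in A$, bounded bilinear forms $V_1,\dots,V_n$ on $A$, and $\phi\in A^*$ with $\phi(1)=1$, such that
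\begin{equation}\label{e:cert}
  \phi(xy)=\sum_{j=1}^n\big(V_j(u_jx,y)-V_j(x,yu_j)\big),\quad x,y\in A.
\end{equation}
In this case one can arrange that $\sum_j\|V_j\|\le250$.
\end{corollary}

\begin{proof}
Evaluating \eqref{e:cert} along a net as in \eqref{e:diag} gives $1=0$, so \eqref{e:cert} is impossible when $A$ is nuclear.

If $A$ is not nuclear, let $\{u_1,\dots,u_n\}$ be a set for which Theorem~\ref{t:main}(\ref{i:h}) fails. Consider the convex set of tuples $(u_j\Delta-\Delta u_j)_{j=1}^n$ with $\Delta\in A\odot A$ and $\mult(\Delta)=1$. It misses the ball of radius $\frac1{250}$ in the $\ell^\infty$-sum of $n$ copies of $A\hat\otimes A$. The Hahn--Banach theorem gives $V_j\in(A\hat\otimes A)^*$ with $\sum_j\|V_j\|\le250$ such that
\[
  \Lambda(\Delta)=\sum_jV_j(u_j\Delta-\Delta u_j)
\]
has real part at least $1$ whenever $\mult(\Delta)=1$. A linear functional whose real part is bounded below on a complex affine subspace is constant on it. Hence $\Lambda$ vanishes on the kernel of $\mult$ in $A\odot A$, and $\Lambda(x\otimes y)=\phi(xy)$ for the bounded functional $\phi(x)=\Lambda(x\otimes1)$. Since $|\phi(1)|\ge1$, dividing $\phi$ and the $V_j$ by $\phi(1)$ finishes the proof.
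\end{proof}

\begin{remark}
Corollary~\ref{c:vn} concerns normal derivations only. If a von Neumann algebra is approximately amenable as a Banach algebra, then Theorem~\ref{t:main} shows that it is a nuclear $C^*$-algebra, and so it is subhomogeneous by Wassermann's theorem \cite{W}.
\end{remark}

\end{document}
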